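\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,framed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}

\title{Deterministic Linear Programming in $O(\log d)^d\, n$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study deterministic algorithms for linear programs with $d$ variables and $n$ constraints in the real RAM model. Since the work of Chazelle and Matou\v{s}ek in 1993, the best running times have had the form $d^{\Theta(d)}n$, the current record being Chan's $d^{(1/2+o(1))d}n$. We give a deterministic algorithm with running time $O(\log d)^d\, n$. For programs with $Kd$ constraints it takes $O(\log (K+2))^d\, n$ time, whereas such a program can have $\Omega(K)^{d/2}$ vertices.

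We build on an idea of Vempala, Wang and Woodruff from distributed optimization: in isotropic coordinates, a cutting-plane method needs very little precision. We show that if the constraints are in isotropic position, then a few coarse cuts make an $\Omega(1/d)$ fraction of them redundant, and all but a constant number of these cuts come from subproblems that lose more than one dimension. Along the way we give a deterministic algorithm that computes a constant-factor Forster transform in $\poly(d)\,n$ time.
\end{abstract}

\section{Introduction}

A linear program with $d$ variables and $n$ constraints can be solved in time polynomial in its bit length. Much less is known when the number of arithmetic operations may depend only on $n$ and $d$. Megiddo \cite{Meg84} proved that $f(d)\,n$ operations suffice for some function $f$, and the growth of $f$ has been a central question in computational geometry ever since.

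For randomized algorithms there was rapid progress. Seidel \cite{Sei91} obtained $O(d!\,n)$ expected time. Clarkson \cite{Cla95} used random sampling to reduce the problem to programs with $O(d^2)$ constraints. Kalai \cite{Kal92} and Matou\v{s}ek, Sharir and Welzl \cite{MSW96} solved these small programs in subexponential time, for a total of $O(d^2n)+2^{O(\sqrt{d\log d})}$.

Deterministic algorithms have stayed far behind. Chazelle and Matou\v{s}ek \cite{CM96} derandomized Clarkson's reduction and obtained $d^{O(d)}n$ time. Later work \cite{BCM99,Cha18} lowered the constant in the exponent, and the best bound we are aware of is Chan's $d^{(1/2+o(1))d}n$.

\begin{question}\label{q:main}
Can linear programs be solved deterministically in $d^{o(d)}n$ time?
\end{question}

The earlier approach meets two obstacles. It replaces random samples by $\eps$-nets, whose deterministic construction takes $d^{\Omega(d)}$ time. It also solves the small programs by brute force, and a polytope with $d^2$ facets can have about $d^{d/2}$ vertices. More generally, a polytope with $Kd$ facets can have $\Omega(K)^{d/2}$ vertices, which leads to a second question.

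\begin{question}\label{q:small}
Can a linear program with $Kd$ constraints be solved deterministically in time $h(K)^d$, for a function $h$ that grows more slowly than every power of $K$?
\end{question}

Our starting point comes from a different model. Vempala, Wang and Woodruff \cite{VWW20} study the communication needed to solve a linear program whose constraints are spread over several servers. They run the center-of-gravity method and observe that, in coordinates that make the current polytope isotropic, each cut can be rounded to $O(\log d)$ bits per coordinate, however long the input numbers are. The number of cuts in their protocol still depends on the bit length, because progress is measured by volume. We keep the principle that coarse cuts suffice in isotropic coordinates, but we make the \emph{constraints} isotropic and measure progress by the number of constraints deleted.

\paragraph{Related Work.}
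Deleting constraints after solving lower-dimensional subproblems is Megiddo's prune-and-search method \cite{Meg84,Cla86,Dye86}. Isotropic position for a set of directions is due to Barthe \cite{Bar98} and Forster \cite{For02}. The use of it closest to ours is by Hopkins, Kane, Lovett and Mahajan \cite{HKLM20}, who locate a point in a hyperplane arrangement with few linear queries. They use the fact that, in this position, an approximation of the point determines its side of many hyperplanes. Strongly polynomial algorithms for the Forster transform were given by Diakonikolas, Tzamos and Kane \cite{DTK23} and by Dadush and Ramachandran \cite{DR24}. Their running times are superlinear in $n$.

\subsection{Our Contributions}

\subsubsection{Linear Programming}
We answer both questions affirmatively. Table~\ref{tab} compares our bound with earlier ones.

\begin{theorem}\label{thm:main}
There is a deterministic real RAM algorithm that, given a linear program with $d\ge2$ variables and $n$ constraints, finds an optimal solution or reports that the program is infeasible or unbounded in $O(\log d)^d\,n$ time.
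\end{theorem}

\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lc}
\hline\hline
Reference & Running Time\\
\hline
Megiddo \cite{Meg84} & $2^{O(2^d)}n$\\
Clarkson \cite{Cla86}, Dyer \cite{Dye86} & $2^{O(d^2)}n$\\
Chazelle and Matou\v{s}ek \cite{CM96} & $d^{(7+o(1))d}n$\\
Br\"onnimann, Chazelle and Matou\v{s}ek \cite{BCM99} & $d^{(5+o(1))d}n$\\
Chan \cite{Cha18} & $d^{(1/2+o(1))d}n$\\
Theorem~\ref{thm:main} & $O(\log d)^d\,n$\\
\hline
\end{tabular}
\caption{Deterministic algorithms for linear programming that are linear in $n$.}\label{tab}
\end{table}

When there are few constraints, the base of the exponential is smaller still.

\begin{theorem}\label{thm:few}
The same task can be performed deterministically in $O(\log(2+n/d))^d\,n$ time.
\end{theorem}

For example, a discounted Markov decision process with $d$ states and $K\ge2$ actions per state is a linear program with $d$ variables and $Kd$ constraints. It can therefore be solved deterministically in $O(\log K)^d K$ time, for every discount factor.

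Neither theorem assumes general position. Both count operations on real numbers, including square roots, and we do not bound the bit length of intermediate values. We also do not reach $2^{O(d)}n$ time, and randomized algorithms remain much faster.

\subsubsection{Isotropic Position}
To keep the running time linear in $n$, we need the following result.

\begin{theorem}\label{thm:iso}
Given $n$ nonzero vectors $a\in\R^k$ with weights $w_a\ge0$ summing to $1$, one can deterministically compute, in $\poly(k)\,n$ time, a subspace $V\ne\{0\}$ and an inner product on $V$ such that every unit vector $e\in V$ satisfies
\[
\sum_{a\in V}w_a\frac{\langle a,e\rangle^2}{\|a\|^2}\ \ge\ \frac1{2k}.
\]
\end{theorem}

\subsection{Our Techniques}

\subsubsection{Pruning}
Solving the program on a flat yields a cut, that is, an inequality whose boundary contains the flat and which holds at every better feasible point. Prune-and-search obtains its cuts from hyperplanes. If each phase uses $\poly(d)$ hyperplanes, the recursion has size $d^{\Omega(d)}$.

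We observe that a cutting-plane method can do most of its work with much smaller flats. We view the optimum as a direction in $\R^{d+1}$ and locate it one coordinate at a time. While $j$ coordinates are still unknown, flats of codimension $j-1$ are enough to find a new coordinate in which the optimum is small. Isotropic position lets us stop at precision $1/(4j^2)$ in this coordinate, independently of both $d$ and the input. So a phase makes only $\poly(j)$ calls of codimension $j$, and it deletes an $\Omega(1/d)$ fraction of the constraints. The resulting recurrence
\[
T(d,n)\le\sum_{j\ge1}\poly(j)\,T(d-j,n)+T\big(d,(1-\Omega(1/d))n\big)+\poly(d,n)
\]
solves to $O(\log(2+n/d))^d\poly(n)$. See Sections~\ref{sec:prune} and~\ref{sec:few}.

\subsubsection{Many Constraints}
For large $n$ we stop pruning when only a $1/\poly(d)$ fraction of the constraints is left, and we ignore those. To make sure that the deleted constraints stay satisfied, we keep the cuts that replaced them. This gives a point that is at least as good as the optimum and violates few constraints, which is what a random sample provides in Clarkson's algorithm. No $\eps$-net is needed. We remove the remaining violations by reweighting, as in \cite{Cla95}, and by taking iterated Radon points, as in \cite{CEMST96}. See Section~\ref{sec:many}.

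\subsubsection{Isotropic Position}
As in \cite{DTK23}, we decrease the Frobenius norm of the second moment matrix by stretching its small eigenspace. The hard case arises when many vectors are extremely close to a subspace, and we must find this subspace in the presence of outliers. We fit it on many small blocks and take a median. The blocks are chosen by the method of conditional expectations. See Section~\ref{sec:iso}.

\section{Preliminaries}

\subsection{Notation}
Let $\cA$ be the $(d+1)$-dimensional space of affine functions on $\R^d$, and let $\one\in\cA$ be the constant function. A \emph{constraint} is an element $a\in\cA$, and $x$ \emph{satisfies} it if $a(x)\ge0$. For a subspace $E\subseteq\cA$, let
\[
F_E=\{x\in\R^d: e(x)=0\text{ for all }e\in E\}.
\]
This flat is empty exactly when $\one\in E$. Otherwise $E$ is the set of all affine functions that vanish on $F_E$. We write $a\equiv b$ if $a-b\in E$. A \emph{positive combination} is a linear combination whose coefficients are nonnegative and not all zero. For matrices, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the Frobenius norm and inner product.

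\subsection{Model of Computation and Problem Setting}
Arithmetic operations, comparisons and square roots of real numbers take unit time. We minimize a linear function $c$. By adding unused variables, we may assume that $d$ exceeds any fixed constant.

\begin{definition}
For $\lambda\in\R$, let $S_\lambda$ be the set of positive combinations of $\one$ and $\lambda\one-c$. Let $S_\infty$ be the set of positive multiples of $\one$. A \emph{$\lambda$-cut} of a set $A$ of constraints is a function
\[
g=s+\sum_{a\in A}\mu_aa,\qquad s\in S_\lambda,\quad \mu_a\ge0.
\]
\end{definition}

A cut is always stored together with its coefficients. We use three immediate facts.
\begin{itemize}
\item[(C1)] A positive combination of $\lambda$-cuts is a $\lambda$-cut.
\item[(C2)] A $\lambda$-cut is a $\lambda'$-cut for every $\lambda'\le\lambda$.
\item[(C3)] A $\lambda$-cut of $A$ is positive at every $x$ that satisfies $A$ and has $c(x)<\lambda$.
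\end{itemize}

\begin{definition}
A \emph{solution} of $(E,A)$ is a triple $(\lambda,x,g)$, where $g\in E$ is a $\lambda$-cut of $A$, and $x\in F_E$ satisfies $A$ and has $c(x)=\lambda$. If $\lambda=\infty$, the point $x$ is omitted.
\end{definition}

Since $g$ vanishes on $F_E$, fact (C3) shows that $x$ is optimal on $F_E$, or that $F_E$ has no feasible point if $\lambda=\infty$. We call $(E,A)$ \emph{bounded} if $c$ is bounded below on the points of $F_E$ that satisfy $A$.

\begin{lemma}\label{lem:bounded}
Linear programming reduces, in $O(dn)$ time, to finding solutions of two instances $(\{0\},A)$ with at most $n+2$ constraints, one of which has the form $\ell=c-\lambda_0\one$.
\end{lemma}
\begin{proof}
For a feasibility problem take $c=0$ and $\ell=0$. In general, let the constraints be $\alpha_i^Tx+\beta_i\ge0$. First solve the feasibility problem $\alpha_i^Ty\ge0$, $-c(y)-1\ge0$. If it is feasible, the original program is infeasible or unbounded, and a second feasibility problem decides which. Otherwise the cut is an identity
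\[
\beta+\sum_i\mu_i\alpha_i^Ty-\mu_0(c(y)+1)=0\qquad\text{with }\beta>0.
\]
Then $\mu_0=\beta$, and every feasible $x$ has $c(x)\ge\lambda_0:=-\sum_i\mu_i\beta_i/\mu_0$. We add the redundant constraint $c-\lambda_0\one$ and solve the resulting program.
\end{proof}

\subsection{Two Tools}
We use Theorem~\ref{thm:iso}, which is proved in Section~\ref{sec:iso}, in the following form.

\begin{corollary}\label{cor:iso}
In the setting of Theorem~\ref{thm:iso}, one can compute in $\poly(k)\,n$ time a subspace $V\ne\{0\}$, an inner product on $V$, and a positive multiple $\tilde a$ of each input vector $a\in V$, such that $\|\tilde a\|^2\le2k$ and $\sum_{a\in V}w_a\langle\tilde a,e\rangle^2=1$ for every unit vector $e\in V$.
\end{corollary}
\begin{proof}
In orthonormal coordinates for the inner product of Theorem~\ref{thm:iso}, let $\tilde a=a/\|a\|$ and $\Sigma=\sum_{a\in V}w_a\tilde a\tilde a^T\succeq I/(2k)$. Now switch to the inner product $x^T\Sigma^{-1}y$.
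\end{proof}

The next lemma bounds the size of all our recursion trees.

\begin{lemma}\label{lem:tree}
Let $b\ge d+1$. Consider a rooted tree in which every node has at most one child of type $0$ and at most $17(j+1)^6$ children of type $j$, for each $j\ge1$. Suppose that on every path from the root, at most $b$ nodes have type $0$ and the types sum to at most $d+1$. Then the tree has $O(b/d)^{d+2}$ nodes.
\end{lemma}
\begin{proof}
Let $p=(d+1)/(2b)\le1/2$, and fix a constant $C\ge2$ with $\sum_{j\ge1}17(j+1)^6C^{-j}\le1/2$. Walk down from the root, moving to the child of type $0$ with probability $1-p$, moving to each child of type $j\ge1$ with probability $(p/C)^j$, and stopping otherwise. At every node the walk stops with probability at least $p/2$. So it ends at any given node with probability at least
\[
(1-p)^b(p/C)^{d+1}\,p/2\ \ge\ e^{-(d+1)}(p/C)^{d+2}.
\]
These probabilities sum to $1$.
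\end{proof}

\section{Pruning Constraints with Coarse Cuts}\label{sec:prune}

In this section we are given a subspace $E\subseteq\cA$ and a set $H$ of constraints, none of them in $E$, with nonnegative weights of positive total $w(H)$. We also have an oracle which, given a subspace $E'\supsetneq E$, replies with some element of $E'$. The \emph{type} of this query is $\dim E'-\dim E$. In our applications the reply is the cut obtained by solving the program on $F_{E'}$.

The procedure is given in Figure~\ref{fig:prune}. It works in the quotient $\cA/E$. To query a subspace of the quotient means to query its preimage in $\cA$. Each combination of replies is remembered with its coefficients, so it is also an element of $\cA$.

\begin{figure}[!htb]
\begin{framed}
\begin{enumerate}
\item Apply Corollary~\ref{cor:iso} to the image of $H$ in $\cA/E$, with the weights scaled to sum to $1$. Let $r=\dim V$ and $W_r=V$. From now on use the inner product on $V$. If any reply below lies in $E$, halt and output it.
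\item For $j=r,r-1,\ldots,2$:
\begin{enumerate}
\item Set $z=0$ and $t=16j^6$. For $i=1,\ldots,t$, query a $(j-1)$-dimensional subspace of $W_j$ orthogonal to $z$, scale the reply to a unit vector $g_i$, and add $g_i$ to $z$.
\item In an orthonormal basis of $W_j$, find the vector $f$ maximizing $\sum_i|\langle g_i,f\rangle|$. Let $v=\sum_i\sigma_ig_i$, where $\sigma_i\in\{\pm1\}$ is the sign of $\langle g_i,f\rangle$.
\item Set $e_j=v/\|v\|$, $z_j=z/\|v\|$ and $W_{j-1}=W_j\cap e_j^\perp$.
\end{enumerate}
\item Query $W_1$ and scale the reply to a unit vector $e_1$. Let $\Gamma=\{e_1\}\cup\{z_j\pm e_j:2\le j\le r\}$.
\item For $a\in V$, write $a_j=\langle a,e_j\rangle$ and $N(a)=\sum_{j\ge2}\eps_j|a_j|$, where $\eps_j=1/(4j^2)$. Let
\[
D=\{a\in H\cap V:|a_1|>2N(a)\}.
\]
\item If some $a\in D$ has $a_1<0$, use Lemma~\ref{lem:cone} to find a positive combination $h$ of $\Gamma$ with $h\equiv-a$, and output $a+h$. Otherwise output $(\Gamma,D)$.
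\end{enumerate}
\end{framed}
\caption{The procedure \textsc{Prune}}\label{fig:prune}
\end{figure}

The vectors $e_1,\ldots,e_r$ form an orthonormal basis of $V$, and $\sum_{j\ge2}\eps_j\le1/4$. We first show that $\Gamma$ contains coarse approximations of both $e_j$ and $-e_j$. Step 2(a) is a perceptron iteration, and using it to find a thin direction is familiar from rescaling algorithms \cite{Bet04,DV08,HR17}.

\begin{lemma}\label{lem:thin}
For each $j\ge2$ we have $\|z_j\|\le\eps_j$, and both $z_j+e_j$ and $z_j-e_j$ are positive combinations of replies.
\end{lemma}
\begin{proof}
Each $g_i$ is orthogonal to the sum of the earlier ones, so at the end $\|z\|=\sqrt t$. Each $g_i$ has $\ell_1$ norm at least $1$ in the chosen basis, so $\|v\|\ge\langle v,f\rangle\ge t/j$. Hence $\|z_j\|\le j/\sqrt t=\eps_j$. Finally, $z\pm v=\sum_i(1\pm\sigma_i)g_i$ has nonnegative coefficients, and it is nonzero because $\|z\|<\|v\|$.
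\end{proof}

\begin{lemma}\label{lem:cone}
Every $a\in V$ with $a_1\ge2N(a)$ is a nonnegative combination of $\Gamma$, and the coefficients can be found in $\poly(d)$ time.
\end{lemma}
\begin{proof}
We use induction on $j$ for $a\in W_j$. If $j=1$ then $a=a_1e_1$ with $a_1\ge0$. For $j\ge2$, let $h=z_j\pm e_j\in W_j$, with the sign of $a_j$. Its $j$-th coordinate has this sign and absolute value at least $3/4$. So there is $\mu\in[0,\frac43|a_j|]$ with $a'=a-\mu h\in W_{j-1}$. Each coordinate $i<j$ changes by at most $\mu\eps_j$. Therefore
\[
a_1'-2N(a')\ \ge\ a_1-2N(a)+2\eps_j|a_j|-\mu\eps_j\Big(1+2\sum_{i\ge2}\eps_i\Big)\ \ge\ a_1-2N(a)\ \ge\ 0,
\]
and the induction hypothesis applies to $a'$.
\end{proof}

Next we bound the weight of $D$. This is where isotropic position is used. Scale the weights so that $w(H)=1$. By Corollary~\ref{cor:iso}, $\sum_aw_a\tilde a_j^2=1$ for every $j$, where the sum is over $H\cap V$. The triangle inequality in $L^2(w)$ gives $\sum_aw_aN(\tilde a)^2\le(\sum_j\eps_j)^2\le1/16$. The quantity $\tilde a_1^2-4N(\tilde a)^2$ is at most $0$ outside $D$, and at most $\|\tilde a\|^2\le2(d+1)$ on $D$. Thus
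\[
\frac34\ \le\ \sum_aw_a\big(\tilde a_1^2-4N(\tilde a)^2\big)\ \le\ 2(d+1)\,w(D).
\]

We summarize the section as follows.

\begin{theorem}\label{thm:prune}
\textsc{Prune} makes at most $17(j+1)^6$ queries of type $j$ for each $j\ge1$, and takes $\poly(d)|H|$ further time. It outputs one of the following.
\begin{enumerate}
\item An element of $E$ that is a positive combination of replies, possibly plus a member of $H$.
\item A set $\Gamma$ of at most $2d+1$ positive combinations of replies, and a set $D\subseteq H$ with $w(D)\ge w(H)/(3(d+1))$, such that each $a\in D$ is congruent modulo $E$ to an explicit positive combination of $\Gamma$.
\end{enumerate}
\end{theorem}

\section{Linear Programs with Few Constraints}\label{sec:few}

In this section we use \textsc{Prune} to solve a bounded instance $(E,A)$. The algorithm is given in Figure~\ref{fig:exact}. The cuts that imply a constraint may have been derived from that same constraint, and Step 3 resolves this circularity.

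\begin{figure}[!htb]
\begin{framed}
\begin{enumerate}
\item If $\one\in E$, return $\lambda=\infty$ and $g=\one$. Delete from $A$ all members of $E$. If $A$ is now empty, pick $x\in F_E$ and return $(c(x),x,c(x)\one-c)$.
\item Run \textsc{Prune} on $A$ with equal weights, replying to a query $E'$ with the cut returned by $\textsc{Exact}(E',A)$. Let $\lambda$ be the least value returned by these calls and $x$ the corresponding point. If the output is an element $g\in E$, return $(\lambda,x,g)$. Otherwise it is $(\Gamma,D)$.
\item For each $a\in D$ in turn, expand its expression in terms of $\Gamma$ to get $a\equiv\mu a+h$, where $\mu\ge0$ and $h$ is a $\lambda$-cut of $A\setminus\{a\}$.
\begin{enumerate}
\item If $\mu\ge1$, return $(\lambda,x,(\mu-1)a+h)$.
\item If $\mu<1$, substitute $h/(1-\mu)$ for $a$ in every member of $\Gamma$, and delete $a$ from $A$.
\end{enumerate}
\item Let $(\lambda',x',g')=\textsc{Exact}(E,A)$. Return $(\lambda',x',g')$ if $\lambda'<\lambda$, and $(\lambda,x,g')$ otherwise.
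\end{enumerate}
\end{framed}
\caption{The algorithm $\textsc{Exact}(E,A)$}\label{fig:exact}
\end{figure}

\subsection{Correctness}
We argue by induction on the recursion. If $A$ is empty in Step 1, boundedness means that $c$ is constant on $F_E$. So $c(x)\one-c\in E$, and the output is a solution.

The instances in Step 2 are bounded because $F_{E'}\subseteq F_E$. By (C2), every reply is a $\lambda$-cut of $A$. If $\lambda<\infty$, then $x$ lies in $F_E$ and satisfies $A$. Hence any $\lambda$-cut of $A$ that lies in $E$ completes $(\lambda,x)$ to a solution. By (C1) and Theorem~\ref{thm:prune}, the element returned in Step 2 is such a cut.

During Step 3, the members of $\Gamma$ remain $\lambda$-cuts of the current set $A$. They are unchanged modulo $E$, since Step 3(b) has $a\equiv h/(1-\mu)$. So the expansion $a\equiv\mu a+h$ always exists, and the function returned in Step 3(a) is a $\lambda$-cut that lies in $E$.

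When Step 3(b) deletes $a$, fact (C3) shows that $a$ holds at every point of $F_E$ that satisfies the remaining constraints and has value below $\lambda$. Going through the deletions in reverse order, every point of $F_E$ that satisfies the final set $A$ and has value below $\lambda$ satisfies all the original constraints. So the instance in Step 4 is bounded, and $x'$ is feasible if $\lambda'<\lambda$. In both cases $g'\in E$ is a $\min\{\lambda,\lambda'\}$-cut by (C2).

\subsection{Running Time}
Let $n=|A|$. Give each call in Step 2 the type of its query, and give the call in Step 4 type $0$. Along a path of the recursion tree, the types sum to at most $\dim\cA=d+1$. Before a call of type $0$, at least $\max\{1,|A|/(3(d+1))\}$ of the current constraints are deleted. So a path contains $O(d\log(2+n/d))$ calls of type $0$. Each call spends $\poly(d)\,n^2$ time outside its children. Lemma~\ref{lem:tree} now gives the following.

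\begin{theorem}\label{thm:exact}
\textsc{Exact} finds a solution of a bounded instance with $n$ constraints in time
\[
O(\log(2+n/d))^{d+2}\,n^2.
\]
\end{theorem}

Together with Lemma~\ref{lem:bounded}, this proves Theorem~\ref{thm:few} for $n\le d^2$, because factors polynomial in $d$ are absorbed into the base. For $n>d^2$, Theorem~\ref{thm:few} follows from Theorem~\ref{thm:main}.

\section{Linear Programs with Many Constraints}\label{sec:many}

In this section we prove Theorem~\ref{thm:main}. We divide the constraints into a set $G$ of \emph{hard} constraints and a set $H$ of \emph{soft} constraints with weights $w$ of total at most $1$. The set $G$ always contains the constraint $\ell$ of Lemma~\ref{lem:bounded}, so $(E,G)$ is bounded.

\begin{definition}
A \emph{$\delta$-solution} of $(E,G,H,w)$ is a triple $(\lambda,x,g)$, where $g\in E$ is a $\lambda$-cut of $G\cup H$, and $x\in F_E$ has $c(x)=\lambda$, satisfies $G$, and violates members of $H$ of total weight at most $\delta$. If $\lambda=\infty$, the point $x$ is omitted.
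\end{definition}

\subsection{Satisfying Most of the Constraints}
Let $\delta_0=1/(8(d+2)^2)$. The algorithm in Figure~\ref{fig:relaxed} computes a $\delta_0$-solution. It passes the weights to its recursive calls without rescaling them.

\begin{figure}[!htb]
\begin{framed}
\begin{enumerate}
\item If $\one\in E$, return $\lambda=\infty$ and $g=\one$. Delete from $H$ all members of $E$.
\item If $w(H)\le\delta_0$, compute and return a solution of $(E,G)$.
\item Run \textsc{Prune} on $H$, replying to a query $E'$ with the cut returned by $\textsc{Relaxed}(E',G,H)$. Let $\lambda$ be the least value returned by these calls and $x$ the corresponding point. If the output is an element $g\in E$, return $(\lambda,x,g)$. Otherwise it is $(\Gamma,D)$.
\item Let $(\lambda',x',g')=\textsc{Relaxed}(E,G\cup\Gamma,H\setminus D)$. Return $(\lambda',x',g')$ if $\lambda'<\lambda$, and $(\lambda,x,g')$ otherwise.
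\end{enumerate}
\end{framed}
\caption{The algorithm $\textsc{Relaxed}(E,G,H)$}\label{fig:relaxed}
\end{figure}

We check correctness by induction. Steps 1 and 2 are clear. The point $x$ in Step 3 satisfies $G$ and violates weight at most $\delta_0$, and all replies are $\lambda$-cuts of $G\cup H$. So the output of Step 3 is correct. The point $x'$ in Step 4 lies in $F_E$ and satisfies $\Gamma$, so it satisfies $D$. It therefore violates weight at most $\delta_0$ in all of $H$. The function $g'$ is a $\lambda'$-cut of $G\cup\Gamma\cup H$, and the members of $\Gamma$ are $\lambda$-cuts of $G\cup H$. Expanding them writes $g'$ as a $\min\{\lambda,\lambda'\}$-cut of $G\cup H$, as required.

For the running time, assign types as before. A call of type $0$ multiplies $w(H)$ by at most $1-1/(3(d+1))$, so a path contains $O(d\log d)$ such calls. Each adds at most $2d+1$ hard constraints. Suppose now that we start from $G=\{\ell\}$ and implement Step 2 by \textsc{Exact}. Then \textsc{Exact} receives $O(d^2\log d)$ constraints, and so it adds only $O(d\log d)$ further calls of type $0$ to any path. Identifying each call that reaches Step 2 with the call of \textsc{Exact} it makes, we can apply Lemma~\ref{lem:tree} to the combined recursion tree. We obtain the following lemma.

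\begin{lemma}\label{lem:relaxed}
\textsc{Relaxed} returns a $\delta_0$-solution. Outside Step 2 it takes $O(\log d)^d(|G|+|H|)$ time. Step 2 is executed $O(\log d)^d$ times, each time with $|G|+O(d^2\log d)$ constraints. If $G=\{\ell\}$ and Step 2 uses \textsc{Exact}, the total time is $O(\log d)^d(1+|H|)$.
\end{lemma}

\subsection{Reducing the Error}
By Radon's theorem, any $d+2$ points of $\R^d$ can be split into two sets whose convex hulls meet. A common point, called a \emph{Radon point}, is found by solving one linear system.

\begin{lemma}\label{lem:radon}
Let $x_1,\ldots,x_{d+2}\in F_E$, and for each $i$ let $g_i\in E$ be a $c(x_i)$-cut of $A$. Let $x$ be a Radon point of the $x_i$. Then $x\in F_E$, one of the $g_i$ is a $c(x)$-cut of $A$, and any constraint violated by $x$ is violated by at least two of the $x_i$.
\end{lemma}
\begin{proof}
The point $x$ is a convex combination of the $x_i$. So $x\in F_E$ and $c(x)\le\max_ic(x_i)$, and (C2) applies to the maximizer. An affine function that is negative at $x$ is negative at some point in each of the two sets.
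\end{proof}

\begin{lemma}\label{lem:boost}
If $w(H)=1$, a $2^{-d^2}$-solution of $(E,G,H,w)$ can be computed from $d^{O(\log d)}$ runs of \textsc{Relaxed} on $(E,G,H)$ with various weights, using $\poly(d)(|G|+|H|)$ additional time per run.
\end{lemma}
\begin{proof}
Suppose that we can compute $\delta$-solutions for all weights of total $1$. We compute $d+2$ of them in sequence. If one has value $\infty$, we return it. Otherwise let $V_i\subseteq H$ be the set violated by the $i$-th point, and let $V_{<i}=V_1\cup\dots\cup V_{i-1}$. For the $i$-th run we use the average of $w$ and of $w$ conditioned on $V_{<i}$, or $w$ itself if $w(V_{<i})=0$. Then $w(V_i)\le2\delta$, and
\[
w(V_i\cap V_{<i})\le2\delta\,w(V_{<i})\le4(d+2)\delta^2.
\]
Summing over $i$ and applying Lemma~\ref{lem:radon}, we get a $4(d+2)^2\delta^2$-solution.

This operation squares the quantity $4(d+2)^2\delta$, which equals $1/2$ for $\delta=\delta_0$. We apply it recursively to depth $\lceil2\log_2d\rceil$.
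\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We show how to solve any instance $(E,A)$ with $\ell\in A$ and $|A|=n$. This suffices by Lemma~\ref{lem:bounded}. Throughout, $H=A$ with equal weights.

If $n<2^{d^2}$, we apply Lemma~\ref{lem:boost} with $G=\{\ell\}$, using \textsc{Exact} in Step 2 of \textsc{Relaxed}. The violated weight is less than $1/n$, so no constraint is violated. The time is $d^{O(\log d)}\cdot O(\log d)^d\,n=O(\log d)^d\,n$.

If $n\ge2^{d^2}$, we apply Lemma~\ref{lem:boost} $d+2$ times. Each time, $G$ consists of $\ell$ and all constraints violated by the earlier points. A value of $\infty$ again gives a solution at once. Otherwise no constraint is violated twice, and Lemma~\ref{lem:radon} gives a solution. In these runs, Step 2 of \textsc{Relaxed} sees instances that contain $\ell$ and have at most
\[
1+(d+1)2^{-d^2}n+O(d^2\log d)\ \le\ d^32^{-d^2}n
\]
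constraints. We solve them by calling the present algorithm recursively.

Choose $B=O(\log d)^d$ so that the first case takes time at most $Bn$, and the second makes at most $B$ recursive calls and takes time at most $Bn$ outside them. For large $d$ we have $Bd^32^{-d^2}\le1/2$. By induction on $n$, the total time is at most $Bn+B\cdot2Bd^32^{-d^2}n\le2Bn$. \qed

\section{Isotropic Position in Linear Time}\label{sec:iso}

It remains to prove Theorem~\ref{thm:iso}. We write $\E$ and $\Pr$ for sums with respect to the weights. The theorem follows from the next lemma.

\begin{lemma}\label{lem:dichotomy}
Given $n$ nonzero vectors in $\R^k$ with weights summing to $1$, one can find in $\poly(k)\,n$ time either an invertible matrix $M$ with $\E[(Ma)(Ma)^T/\|Ma\|^2]\succeq I/(2k)$, or a subspace of some dimension $0<p<k$ that contains vectors of total weight at least $p/k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
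Whenever Lemma~\ref{lem:dichotomy} returns a subspace, restrict to the vectors in it, rescale their weights to sum to $1$, and repeat. After at most $k$ rounds we obtain a matrix $M$ on a subspace $V$ whose original weight is at least $\dim V/k$. For the inner product $\langle Mx,My\rangle$, the sum in the theorem is at least $\frac{\dim V}{k}\cdot\frac1{2\dim V}=\frac1{2k}$.
\end{proof}

For the rest of the section, let $\gamma=1/(3k^2)$ and let $K=(2k)^C$ for a sufficiently large constant $C$.

\subsection{Fitting a Linear Map in the Presence of Outliers}
The following lemma is a derandomized median-of-means estimate \cite{NY83}.

\begin{lemma}\label{lem:fit}
Suppose we are given $n$ pairs $(u,v)\in\R^p\times\R^{k-p}$ with weights summing to $1$, where $\|u\|\le1$ and $\E[uu^T]\succeq\frac\gamma2I$. In $\poly(k)\,n$ time one can compute a matrix $R_0$ such that, for every matrix $R$ and every $\sigma\ge0$,
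\[
\Pr\big[\|v-Ru\|>\sigma\big]\le1/K\quad\Longrightarrow\quad\|R-R_0\|\le K\sigma.
\]
\end{lemma}
\begin{proof}
Let $N$ be the least power of two with $N\ge Kn$. Form a list of $N$ pairs $(u_i,v_i)$, with repetitions, in which the frequency of each input pair is within $1/N$ of its weight. The average of $u_iu_i^T$ over the list is at least $\frac\gamma4I$, and a set of weight at most $1/K$ occupies at most a $2/K$ fraction of the list. Index the list by bit strings of length $\log_2N$.

Fix $m=\poly(k)$ with $8k\ln(1+m)\le\gamma m/8$. We may assume $K\ge10km$. We choose strings $s_1,\ldots,s_m$ in turn, and let \emph{block $i$} consist of the pairs with indices $i\oplus s_1,\ldots,i\oplus s_m$. Let $B_i=I+\sum uu^T$, summed over the part of block $i$ chosen so far. We take the next string $s$ so that
\begin{equation}\label{eq:shift}
\sum_iu_{i\oplus s}^TB_i^{-1}u_{i\oplus s}\ \ge\ \frac\gamma4\sum_i\tr B_i^{-1}.
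\end{equation}
A uniformly random $s$ satisfies \eqref{eq:shift} in expectation, and we fix its bits one at a time. For each prefix $q$, precompute the sums $P_q$ of $B_i^{-1}$ and $Q_q$ of $u_iu_i^T$ over the indices that start with $q$. Given that $s$ starts with a string $s'$ of length $j$, the expectation of the left side is
\[
\frac{2^j}N\sum_{q\in\{0,1\}^j}\langle P_q,Q_{q\oplus s'}\rangle .
\]
This takes $2^j\poly(k)$ time to evaluate, so $s$ is found in $\poly(k)N$ time.

Each term $y$ on the left of \eqref{eq:shift} lies in $[0,1]$ and increases $\ln\det B_i$ by $\ln(1+y)\ge y/2$. Also $\ln\det B_i\le k\ln(1+m)$, and $\tr B_i^{-1}$ never increases. So at the end
\[
\frac1N\sum_i\tr B_i^{-1}\ \le\ \frac{8k\ln(1+m)}{\gamma m}\ \le\ \frac18 .
\]
Hence at least $3/4$ of the blocks have $\tr B_i^{-1}\le1/2$, which implies $\sum uu^T\succeq I$. For these blocks compute $R_i=(\sum vu^T)(\sum uu^T)^{-1}$, and for the others set $R_i=0$. Let $R_0$ be the entrywise median of these $N$ matrices, found by linear-time selection \cite{BFPRT73}.

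Now let $R$ and $\sigma$ satisfy the hypothesis. At most a $2m/K\le1/5$ fraction of the blocks contain a pair with $\|v-Ru\|>\sigma$. So more than half of the blocks contain no such pair and have $\tr B_i^{-1}\le1/2$. For each of them,
\[
\|R_i-R\|=\Big\|\Big(\sum(v-Ru)u^T\Big)\Big(\sum uu^T\Big)^{-1}\Big\|\le m\sigma.
\]
Every entry of $R_0-R$ is therefore at most $m\sigma$ in absolute value, and $\|R_0-R\|\le km\sigma\le K\sigma$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:dichotomy}}
We repeatedly apply invertible maps to the vectors and rescale them to unit length. Let $\Sigma=\E[aa^T]$. We show that each iteration takes $\poly(k)\,n$ time, and either terminates or lowers $\|\Sigma\|^2$ by $1/\poly(k)$. Since $0\le\|\Sigma\|^2\le1$, this proves the lemma.

Let $\beta=K^{-12}$. We first rotate the coordinates so that $\Sigma$ is within $\beta^5$ of its diagonal part $\Lambda$. Jacobi's method does this in $\poly(k)$ time, since each of its rotations multiplies the squared off-diagonal norm by at most $1-2/k^2$ \cite{GVL13}. If all diagonal entries are at least $2/(3k)$, then $\Sigma\succeq I/(2k)$ and we terminate.

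Otherwise, since $\tr\Lambda=1$, two consecutive entries in sorted order differ by at least $\gamma$. Let $U$ be spanned by the $p$ coordinates above this gap, and write $a=(a_+,a_-)\in U\times U^\perp$. The block $\Lambda_U$ satisfies
\begin{equation}\label{eq:heavy}
\Lambda_U\succeq\gamma I,\qquad\tr\Lambda_U\ \ge\ \frac pk+\frac{p(k-p)}k\gamma\ \ge\ \frac pk+\frac\gamma2 .
\end{equation}
If $\Sigma$ changes to $\Sigma+\Delta$, then $\|\Delta\|\le2$, and so
\begin{equation}\label{eq:pot}
\|\Sigma+\Delta\|^2-\|\Sigma\|^2\ \le\ 2\langle\Lambda,\Delta\rangle+\|\Delta\|^2+4\beta^5 .
\end{equation}
We also use the following consequence of the gap. If a unit vector $a$ moves so that $\|a_-\|^2$ grows by $y$ while $a_+$ and $a_-$ keep their directions, then $a^T\Lambda a$ drops by at least $\gamma y$. This includes the case where $a_-$ is initially zero.

\paragraph{Case 1: $\E[\|a_+\|\|a_-\|]\ge\beta$.}
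Multiply every $a_-$ by $1+h$, where $0<h\le1$, and rescale. Each unit vector moves by $O(h)$, so $\|\Delta\|=O(h)$. The quantity $\|a_-\|^2$ grows by at least $\frac h2\|a_+\|^2\|a_-\|^2$, so $\langle\Lambda,\Delta\rangle\le-\gamma h\beta^2/2$. Take $h$ to be a small constant times $\gamma\beta^2$. By \eqref{eq:pot}, $\|\Sigma\|^2$ drops by $\Omega(\gamma^2\beta^4)$.

\paragraph{Case 2: $\E[\|a_+\|\|a_-\|]<\beta$.}
Let $H_+$ be the set of vectors with $\|a_+\|\ge\|a_-\|$. Let $a^\circ$ be the unit vector along $a_+$ for $a\in H_+$, and along $a_-$ otherwise. Then $\|a-a^\circ\|\le2\|a_+\|\|a_-\|$, so the matrix $\Sigma^\circ=\E[a^\circ(a^\circ)^T]$ is within $4\beta$ of $\Sigma$.

Put $(u,v)=(a_+,a_-)/\|a_+\|$ for $a\in H_+$, and $(u,v)=(0,0)$ otherwise. Then $\E\|v\|\le2\beta$. The matrix $\E[uu^T]$ is the $U$-block of $\Sigma^\circ$, so it is within $5\beta$ of $\Lambda_U$. Its trace is $w(H_+)$. By \eqref{eq:heavy},
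\[
\E[uu^T]\succeq\frac\gamma2I,\qquad w(H_+)\ge\frac pk+\frac\gamma3 .
\]
Compute $R_0$ by Lemma~\ref{lem:fit}. By weighted selection, compute the least $\sigma\ge0$ with $\Pr[\|v-R_0u\|>\sigma]\le1/K$. If $\sigma=0$, the graph of $R_0$ is a $p$-dimensional subspace of weight at least $w(H_+)-1/K\ge p/k$, and we terminate.

Suppose $\sigma>0$. We claim that
\begin{equation}\label{eq:nofit}
\Pr\big[\|v-Ru\|>\sigma/(2K)\big]>1/K\qquad\text{for every }R.
\end{equation}
Otherwise Lemma~\ref{lem:fit} gives $\|R-R_0\|\le\sigma/2$. Then $\|v-R_0u\|\le\sigma/2+\sigma/(2K)<\sigma$ outside a set of weight at most $1/K$, contrary to the choice of $\sigma$. Next, Markov's inequality gives $\Pr[\|v\|>2K\beta]\le1/K$. Applying Lemma~\ref{lem:fit} with $R=0$, we get $\|R_0\|\le2K^2\beta$, and hence $\sigma\le4K^2\beta$.

Let $t=1/(\sigma\sqrt K)\ge K^9$. For a matrix $R$, define
\[
r=t(v-Ru),\qquad\rho=\frac{\|r\|^2}{1+\|r\|^2},\qquad\cL(R)=\E[\rho].
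\]
The choice of $\sigma$ gives $\cL(R_0)\le2/K$, and \eqref{eq:nofit} gives $\cL(R)\ge1/(8K^4)$ for every $R$. As a function of $tR$, the gradient of $\cL$ is
\[
-2\,\E\left[\frac{ru^T}{(1+\|r\|^2)^2}\right],
\]
which is bounded and Lipschitz with absolute constants. Starting from $R_0$, run gradient descent on $tR$ with a small constant step size, until the gradient has norm at most $1/(8K^4)$. Every step lowers $\cL$ by $\Omega(K^{-8})$, so there are $O(K^7)$ steps. The final $R$ satisfies $\|R\|\le\|R_0\|+O(K^7)/t\le1$, and $\cL=\cL(R)$ lies in $[1/(8K^4),2/K]$.

We now apply the map $(a_+,a_-)\mapsto(a_+,t(a_--Ra_+))$ and compare the new second moment matrix with $\Sigma^\circ$. A vector outside $H_+$ becomes a multiple of $(a_+/t,\,a_--Ra_+)$. After rescaling it is within $O(\|a_+\|)$ of $a^\circ$, so these vectors contribute $O(\beta)$ to the difference in total.

A vector in $H_+$ becomes $(u,r)/\sqrt{1+\|r\|^2}$, whereas $a^\circ=(u,0)$. These vectors lower the inner product with $\Lambda$ by at least $\gamma\cL$. They change the two diagonal blocks by $-\E[\rho\,uu^T]$ and $\E[rr^T/(1+\|r\|^2)]$, each of norm at most $\cL$. They change the off-diagonal block by
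\[
\E\left[\frac{ru^T}{1+\|r\|^2}\right]=\E\left[\frac{ru^T}{(1+\|r\|^2)^2}\right]+\E\left[\rho\,\frac{ru^T}{1+\|r\|^2}\right].
\]
The first term has norm at most $\cL/2$ by the stopping rule. So does the second, because $\|r\|/(1+\|r\|^2)\le1/2$.

Since $\|\Sigma-\Sigma^\circ\|\le4\beta$, we conclude that $\langle\Lambda,\Delta\rangle\le-\gamma\cL+O(\beta)$ and $\|\Delta\|=O(\cL+\beta)$. By \eqref{eq:pot}, $\|\Sigma\|^2$ changes by at most
\[
-2\gamma\cL+O(\cL^2+\beta)\ \le\ -\gamma\cL\ \le\ -\frac{\gamma}{8K^4}.
\]
This completes the proof of Lemma~\ref{lem:dichotomy}. \qed

\section{Discussion}
The factor $\log d$ in the base arises because the number of constraints must be halved $O(\log d)$ times, and each halving uses $O(d)$ subproblems of codimension one. Whether $2^{O(d)}n$ deterministic time is possible remains open, as does a deterministic subexponential bound. Unlike the algorithms of \cite{Cla95,MSW96,CM96}, ours uses the linear structure of the constraints, and we do not know whether a similar bound holds for general LP-type problems. It would also be useful to have a version in which the intermediate numbers have polynomial bit length.

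\begin{thebibliography}{99}
\small
\bibitem{Bar98} F. Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Inventiones Mathematicae}, 1998.
\bibitem{Bet04} U. Betke. Relaxation, new combinatorial and polynomial algorithms for the linear feasibility problem. \emph{Discrete \& Computational Geometry}, 2004.
\bibitem{BFPRT73} M. Blum, R. Floyd, V. Pratt, R. Rivest and R. Tarjan. Time bounds for selection. \emph{Journal of Computer and System Sciences}, 1973.
\bibitem{BCM99} H. Br\"onnimann, B. Chazelle and J. Matou\v{s}ek. Product range spaces, sensitive sampling, and derandomization. \emph{SIAM Journal on Computing}, 1999.
\bibitem{Cha18} T. M. Chan. Improved deterministic algorithms for linear programming in low dimensions. \emph{ACM Transactions on Algorithms}, 2018. Preliminary version in SODA 2016.
\bibitem{CM96} B. Chazelle and J. Matou\v{s}ek. On linear-time deterministic algorithms for optimization problems in fixed dimension. \emph{Journal of Algorithms}, 1996. Preliminary version in SODA 1993.
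\bibitem{Cla86} K. L. Clarkson. Linear programming in $O(n\times3^{d^2})$ time. \emph{Information Processing Letters}, 1986.
\bibitem{Cla95} K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{Journal of the ACM}, 1995.
\bibitem{CEMST96} K. L. Clarkson, D. Eppstein, G. L. Miller, C. Sturtivant and S.-H. Teng. Approximating center points with iterative Radon points. \emph{International Journal of Computational Geometry \& Applications}, 1996.
\bibitem{DR24} D. Dadush and A. Ramachandran. Strongly polynomial frame scaling to high precision. In \emph{SODA}, 2024.
\bibitem{DTK23} I. Diakonikolas, C. Tzamos and D. M. Kane. A strongly polynomial algorithm for approximate Forster transforms and its application to halfspace learning. In \emph{STOC}, 2023.
\bibitem{DV08} J. Dunagan and S. Vempala. A simple polynomial-time rescaling algorithm for solving linear programs. \emph{Mathematical Programming}, 2008.
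\bibitem{Dye86} M. E. Dyer. On a multidimensional search technique and its application to the Euclidean one-centre problem. \emph{SIAM Journal on Computing}, 1986.
\bibitem{For02} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{Journal of Computer and System Sciences}, 2002.
\bibitem{GVL13} G. H. Golub and C. F. Van Loan. \emph{Matrix Computations}, 4th edition, Section 8.5. Johns Hopkins University Press, 2013.
\bibitem{HR17} R. Hoberg and T. Rothvoss. An improved deterministic rescaling for linear programming algorithms. In \emph{IPCO}, 2017.
\bibitem{HKLM20} M. Hopkins, D. Kane, S. Lovett and G. Mahajan. Point location and active learning: learning partitions almost optimally. In \emph{FOCS}, 2020.
\bibitem{Kal92} G. Kalai. A subexponential randomized simplex algorithm. In \emph{STOC}, 1992.
\bibitem{MSW96} J. Matou\v{s}ek, M. Sharir and E. Welzl. A subexponential bound for linear programming. \emph{Algorithmica}, 1996.
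\bibitem{Meg84} N. Megiddo. Linear programming in linear time when the dimension is fixed. \emph{Journal of the ACM}, 1984.
\bibitem{NY83} A. Nemirovski and D. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{Sei91} R. Seidel. Small-dimensional linear programming and convex hulls made easy. \emph{Discrete \& Computational Geometry}, 1991.
\bibitem{VWW20} S. S. Vempala, R. Wang and D. P. Woodruff. The communication complexity of optimization. In \emph{SODA}, 2020.
\end{thebibliography}

\end{document}
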